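# Learning Topic Models and Overcomplete ICA with Arbitrary Components in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Provable algorithms for latent Dirichlet allocation (LDA) and independent component analysis (ICA) rely on geometric conditions such as anchor words, full rank, or incoherence. Without such conditions, the known algorithms take exponential time. We show that, for learning the distribution of the data, these conditions can be removed at quasi-polynomial cost. The key property is *moment determinacy*: in any dimension, a sum of independent gamma components with shapes at least $\alpha$ is approximately determined by its moments of order $O(\alpha^{-1}\log^4 n)$, where $n$ bounds the problem size. As a result, an LDA model with $K$ arbitrary topics and known total concentration can be learned in total variation, by a model with at most $K$ topics, in time $\exp\{O(\alpha^{-1}\log^7 n)\}$. The document length we use is optimal up to logarithmic factors. We also obtain a quasi-polynomial algorithm for overcomplete ICA with Laplace or gamma sources and an arbitrary mixing matrix.

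## 1 Introduction

Many scientific models describe an observation as a random combination of unobserved components. The components may be topics in a document (Blei, Ng and Jordan, 2003), ancestral populations in a genome (Pritchard, Stephens and Donnelly, 2000), or sources in a signal (Comon, 1994; Lewicki and Sejnowski, 2000). They are often similar to one another, and they may outnumber the observed coordinates.

These features make fitting difficult. Consider LDA with $K$ topics on a vocabulary of size $d$, and let $P^{(N)}$ be the law of a document with $N$ words. Arora, Ge and Moitra (2012) gave a polynomial-time algorithm for topics that have anchor words, and asked whether learning becomes hard without them. Anandkumar et al. (2012) replaced anchor words with linear independence, at a cost that grows with the condition number of the topic matrix.

When the topics are arbitrary, recovering them individually is ill posed. It is still meaningful to ask for an LDA model that is close to $P^{(N)}$ in total variation, and maximum likelihood achieves this with polynomially many documents (Nguyen and Ho, 2026, Proposition 1). The open question is therefore *computational*. To our knowledge, every existing method for arbitrary topics takes time exponential in at least one of $K$, $d$ and $N$, even under the uniform Dirichlet prior. The same gap exists for overcomplete ICA with an arbitrary mixing matrix.

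Low-order moments might seem unable to close this gap, since exact identification of $K$ topics can require $2K$ words per document (Nguyen and Ho, 2026). We show that this obstacle does not affect approximate learning. Components can escape low-order moments only by crowding together. Crowded components smooth the distribution enough that their exact positions no longer matter. Section 2.4 gives a fuller comparison with earlier work.

**Summary of Contributions.** Let $\alpha\in(0,1]$ be a lower bound on the Dirichlet or shape parameters, and let $n$ bound all size and accuracy parameters.

1. We define *moment determinacy* and prove that it holds at order $O(\alpha^{-1}\log^4 n)$ for every configuration of components.
2. We give a procedure that matches these moments using at most $K$ components.
3. We prove that LDA with arbitrary topics is properly learnable in time $\exp\{O(\alpha^{-1}\log^7 n)\}$. This is quasi-polynomial whenever $1/\alpha$ is at most polylogarithmic.
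4. We show that the document length needed to approximately determine the law of long documents is $1/\alpha$, up to logarithmic factors.
5. We prove that overcomplete ICA with Laplace or gamma sources is learnable in quasi-polynomial time, with no dependence on the mixing matrix.

## 2 Methodology

We begin with moment determinacy, which reduces learning to moment matching. We then give the matching procedure and describe the models it covers.

The components lie in a set $\mathcal A\subset\mathbb R^d$, which is either the probability simplex or the Euclidean unit ball. Let $\mathcal C$ be the cone it generates, so $\mathcal C=[0,\infty)^d$ or $\mathcal C=\mathbb R^d$. A *component measure* is a finitely supported positive measure $\mu=\sum_{k=1}^K\alpha_k\delta_{a_k}$ on $\mathcal A$. Its total mass is $\bar\alpha=\sum_k\alpha_k$, and it defines the random vector
$$Y_\mu=\sum_{k=1}^K\gamma_ka_k,\qquad \gamma_k\overset{\text{ind}}{\sim}\mathrm{Gamma}(\alpha_k,1).$$

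### 2.1 Moment Determinacy

For a multi-index $\beta$, write $m_\beta(\mu)=\int a^\beta\,\mu(\mathrm da)$. Define the *moment discrepancy*
$$\Delta_L(\mu,\nu)=\max_{|\beta|\le L}|m_\beta(\mu)-m_\beta(\nu)|.$$
The cumulant generating function of $Y_\mu$ is $x\mapsto-\int\log(1-a^\top x)\,\mu(\mathrm da)$. Hence its joint cumulants are
$$\operatorname{cum}_\beta(Y_\mu)=(|\beta|-1)!\,m_\beta(\mu),\qquad|\beta|\ge1.\tag{1}$$

We compare distributions using test functions that can vary at scale $1/n$. Write $\partial_v$ for the derivative in direction $v$. Let $\mathcal F_n$ be the set of smooth functions $f:\mathcal C\to[-1,1]$ such that
$$|\partial_{v_1}\cdots\partial_{v_j}f|\le(jn)^j\,\|v_1\|\cdots\|v_j\|\quad\text{for all } j\ge1 \text{ and } v_1,\dots,v_j\in\mathbb R^d.$$
The *distribution-level discrepancy* is
$$\rho_n(\mu,\nu)=\sup_{f\in\mathcal F_n}|\mathbb Ef(Y_\mu)-\mathbb Ef(Y_\nu)|.$$

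**Definition 1 (Moment determinacy).** A component measure $\mu$ is *$(L,\delta)$-determined at resolution $n$* if every component measure $\nu$ with $\Delta_L(\mu,\nu)\le\delta$ satisfies $\rho_n(\mu,\nu)\le1/n$.

The competitor $\nu$ may have any number of atoms and arbitrarily small weights. This matters because we do not control the weights that our algorithm returns. Approximating a function in $\mathcal F_n$ directly by a polynomial can require degree of order $n$, even on an interval. We will obtain determinacy with $L$ polylogarithmic in $n$.

### 2.2 A Moment-matching Procedure

Let $\Phi_L(a)=(a^\beta)_{|\beta|\le L}$. Given estimates $\widehat m_\beta$ of $m_\beta(\mu)$ for $|\beta|\le2L$, the procedure has four steps.

1. **Subspace.** Let $\mathcal U$ be the span of the top $K$ eigenvectors of the matrix $(\widehat m_{\beta+\beta'})_{|\beta|,|\beta'|\le L}$.
2. **Cover.** List points $v\in\mathcal A$ with $\Phi_L(v)$ close to $\mathcal U$, in such a way that every true component is close to a listed point.
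3. **Match.** Use linear programming to find nonnegative weights on the list that nearly reproduce the moments of order at most $L$.
4. **Prune.** Reduce the support to at most $K$ points while preserving the projection of the moment vector onto $\mathcal U$.

Appendix C gives the tolerances. Running times count arithmetic operations on real numbers, and the spectral decomposition of a symmetric matrix is charged polynomial cost.

### 2.3 Modeling Framework

**Example 1 (Latent Dirichlet Allocation).** Let $\mathcal A$ be the simplex. Draw $\vartheta\sim\mathrm{Dir}(\alpha_1,\dots,\alpha_K)$, then draw $N$ words independently from $\sum_k\vartheta_ka_k$. Call the resulting law $P^{(N)}_\mu$. We can write $Y_\mu=\bar\gamma\sum_k\vartheta_ka_k$, where $\bar\gamma\sim\mathrm{Gamma}(\bar\alpha,1)$ is independent of $\vartheta$. Therefore
$$\mathbb E\big[(Y_\mu)_{x_1}\cdots(Y_\mu)_{x_j}\big]=\bar\alpha(\bar\alpha+1)\cdots(\bar\alpha+j-1)\,P^{(j)}_\mu(x_1,\dots,x_j).\tag{2}$$
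Given $\bar\alpha$, equations (1) and (2) show that $P^{(L)}_\mu$ and the moments of $\mu$ up to order $L$ determine each other. This is the correspondence of Do et al. (2025).

**Example 2 (Overcomplete ICA).** Let $X=Y_\mu+W$, where $W\sim\mathcal N(0,\Omega)$ is independent noise and $\Omega$ may be zero. Here the vectors $a_k\in\mathbb R^d$ are unrestricted, since a preliminary linear map will move them into the unit ball. A Laplace variable is the difference of two independent exponential variables. So $m$ Laplace sources with mixing vectors $b_1,\dots,b_m$ correspond to $\mu=\sum_j(\delta_{b_j}+\delta_{-b_j})$, with $\alpha=1$ and $K=\bar\alpha=2m$.

### 2.4 Related Work

Other guarantees for topic models assume dominant topics (Bansal, Bhattacharyya and Kannan, 2014) or structured sparsity (Anandkumar et al., 2013). The closest work with no condition on the topics is Li et al. (2015). They learn any mixing distribution on a $K$-dimensional subspace in transportation distance, using polynomially long documents and a sample size exponential in $K$. Their class is broader than LDA. For documents with a single topic, Rabani, Schulman and Swamy (2014) show that $2K-1$ words are needed. Do et al. (2025) and Nguyen and Ho (2026) prove identifiability and estimation rates for LDA with linearly dependent topics, treating $K$ as fixed.

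Algorithms for overcomplete ICA and dictionary learning typically require well-conditioned tensor powers of the mixing vectors (Goyal, Vempala and Xiao, 2014), or bounds on their spectral norm or pairwise correlations (Barak, Kelner and Steurer, 2015; Ma, Shi and Steurer, 2016). The laws of $Y_\mu$ are multivariate gamma convolutions (Bondesson, 1992), for which Laverny (2022) and Gonin, Masiello and Maume-Deschamps (2026) propose estimators based on cumulants and Stein operators. Moment matching also underlies the learning of Poisson multinomial distributions, at a cost exponential in the dimension (Daskalakis, Kamath and Tzamos, 2015).

Our proofs use several known ideas. The covering step is due to Diakonikolas and Kane (2020), and we include a short proof of the version we need. The semigroup comparison is the generator form of Stein's method (Barbour, 1988; Arras and Houdré, 2019). We credit the other tools where they are used. The main new step is the polynomial approximation in Lemma B.4, which combines smoothing with exact interpolation.

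## 3 Application to Latent Dirichlet Allocation

This section and the next state our learning guarantees. The general theory behind them is in Appendix A, and the proofs are in Appendices B–E. Let
$$n=\max\{2,\,d,\,K,\,\bar\alpha,\,1/\alpha,\,N,\,1/\varepsilon\}.$$

**Theorem 1.** *Consider an LDA model with $K$ arbitrary topics and Dirichlet parameters $\alpha_k\ge\alpha$. There is an algorithm that is given $K,\alpha,\bar\alpha,N,\varepsilon$ and $\exp\{O(\alpha^{-1}\log^6n)\}$ independent documents of length $O(\alpha^{-1}\log^4n)$. It runs in time $\exp\{O(\alpha^{-1}\log^7n)\}$. With probability at least $0.99$, it returns an LDA model $\nu$ with at most $K$ topics and total concentration $\bar\alpha$ such that*
$$d_{\mathrm{TV}}\big(P^{(N)}_\mu,P^{(N)}_\nu\big)\le\varepsilon.$$

The individual parameters $\alpha_k$ are unknown, and the fitted ones may be smaller than $\alpha$. Knowledge of $\bar\alpha$ is also assumed by Anandkumar et al. (2012). Longer training documents can be truncated. If only documents shorter than the stated length are available, a histogram learns their law within the same time bound.

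The next result shows that the document length cannot be substantially reduced.

**Theorem 2.**

*(a) There is $L=O(\alpha^{-1}\log^4n)$ with the following property. If $\mu$ is as in Theorem 1 and $\nu$ is any LDA model with the same total concentration and $P^{(L)}_\nu=P^{(L)}_\mu$, then $d_{\mathrm{TV}}(P^{(N)}_\mu,P^{(N)}_\nu)\le\varepsilon$.*

*(b) Suppose $K\ge2$ and $\alpha K\log(8K)\le1/8$. There are two LDA models on three words, each with $K$ topics and all Dirichlet parameters equal to $\alpha$, such that $P^{(K-1)}_\mu=P^{(K-1)}_\nu$ but $d_{\mathrm{TV}}(P^{(N)}_\mu,P^{(N)}_\nu)\ge1/2$ for $N\ge288K^2$.*

For small $\alpha$, part (b) allows $K$ of order $1/\{\alpha\log(1/\alpha)\}$. The two parts therefore agree up to logarithmic factors.

## 4 Application to Overcomplete Independent Component Analysis

We now turn to Example 2. Let $n=\max\{2,d,K,\bar\alpha,1/\alpha,1/\varepsilon\}$.

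**Theorem 3.** *Let $X=\sum_{k=1}^K\gamma_ka_k+W$, with arbitrary $a_k\in\mathbb R^d$, shapes $\alpha_k\ge\alpha$, and $W\sim\mathcal N(0,\Omega)$. There is an algorithm that is given $K,\alpha,\bar\alpha,\Omega,\varepsilon$ and independent copies of $X$, and that uses $\exp\{O(\alpha^{-6}\log^7n)\}$ samples and time. It returns a sum of at most $K$ gamma components and a Gaussian vector. With probability at least $0.99$, the law of this sum is within total variation distance $\varepsilon$ of the law of $X$.*

In particular, every linear image in $\mathbb R^d$ of $m$ independent Laplace variables can be learned in time $\exp\{O(\log^7(2md/\varepsilon))\}$. The bound does not involve the norms of the mixing vectors, their angles, or any singular value. The returned Gaussian covariance is $\Omega$ plus a small multiple of the sample covariance.

## 5 Discussion

We have shown that geometric conditions on the components are unnecessary for learning LDA and gamma-source ICA in quasi-polynomial time, provided the Dirichlet or shape parameters are at least inverse polylogarithmic. The guarantee concerns the distribution of the data. The fitted components need not be close to the true ones.

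Three questions remain. First, we do not know whether polynomial time is possible, and we have not optimized the powers of $\log n$. Second, our bound is not useful for very sparse priors such as $\alpha=1/K$. Theorem 2(b) shows that sparse priors can require much longer documents. Third, it would be useful to remove the assumption that $\bar\alpha$ is known in Theorem 1.

---

# Supplementary Materials

## A Moment Determinacy and Moment Matching

Throughout, $O(\cdot)$ hides absolute constants. We assume that $n$ exceeds a sufficiently large absolute constant. Increasing $n$ to this constant changes only the constants in Theorems 1–3.

### A.1 General Theory

**Assumption A.1.** The measure $\mu=\sum_{k=1}^K\alpha_k\delta_{a_k}$ satisfies the following conditions.

(a) *The weights are bounded below:* $\alpha_k\ge\alpha$ for all $k$, where $\alpha\in(0,1]$.

(b) *The size is bounded:* $a_k\in\mathcal A$ for all $k$, and $\max\{d,K,\bar\alpha,1/\alpha\}\le n$.

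**Remark A.1 (Discussion of Assumption A.1).** Nothing is assumed about the relative positions of the components. They may coincide, and $K$ may exceed $d$. Part (a) ensures that each component provides some smoothing.

**Theorem A.1.** *There is an absolute constant $C\ge1$ such that, with $L=\lceil C\alpha^{-1}\log^4n\rceil$, every $\mu$ satisfying Assumption A.1 is $(L,n^{-CL})$-determined at resolution $n$.*

*Proof idea.* Stein's method reduces the claim to bounding $\int g\,\mathrm d(\mu-\nu)$, where $g(a)=\mathbb Ef(Y_\mu+Ea)$ and $E$ is a standard exponential variable. At points of low leverage, $g$ is close to a Taylor polynomial. Points of high leverage split into few linearly independent blocks, so $g$ can be interpolated on them exactly. A polynomial selector joins the two approximations. Positivity of $\nu$ then extends the comparison to its atoms.

**Theorem A.2.** *Suppose Assumption A.1 holds. Let $s=\lfloor\log_2K\rfloor+1$, $L\ge s$ and $0<\delta\le n^{-L}$. Given numbers with $|\widehat m_\beta-m_\beta(\mu)|\le\delta^{64s}$ for all $|\beta|\le2L$, the procedure of Section 2.2 returns a component measure $\nu$ with at most $K$ atoms and $\Delta_L(\mu,\nu)\le\delta$. It runs in time $\delta^{-O(s^2)}$.*

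### A.2 Results for Specific Observation Models

In both applications, the discrepancy $\rho$ controls total variation.

**Proposition A.1 (Documents).** *Suppose Assumption A.1 holds with $\mathcal A$ the simplex, $N\le n$, and $\nu$ has total mass $\bar\alpha$. Then*
$$d_{\mathrm{TV}}\big(P^{(N)}_\mu,P^{(N)}_\nu\big)\le n^3\rho_{n^2}(\mu,\nu).$$

**Proposition A.2 (Continuous observations).** *Suppose Assumption A.1 holds with $\mathcal A$ the unit ball, and $X=Y_\mu+W$ satisfies $(\alpha/4)I\preceq\operatorname{Cov}(X)\preceq\alpha I$. Let $\sigma=n^{-6/\alpha}$, and let $Z\sim\mathcal N(0,I)$ be independent of the other variables. Then for every component measure $\nu$,*
$$d_{\mathrm{TV}}(X,\;Y_\nu+W+\sigma Z)\le n^{-2}+\rho_{1/\sigma}(\mu,\nu).$$

## B Proof of Moment Determinacy

### B.1 Notation

Write $Y=Y_\mu$. For a polynomial $G$ on $\mathbb R^d$, let $\|G\|_1$ be the sum of the absolute values of its coefficients. This norm is submultiplicative, and $|G|\le\|G\|_1$ on $\mathcal A$. If $\deg G\le L$, then
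$$\Big|\int G\,\mathrm d(\mu-\nu)\Big|\le\|G\|_1\,\Delta_L(\mu,\nu).\tag{B.1}$$

Consider the smooth functions on $\mathcal C$ that are bounded and have bounded derivatives of each order. For $a\in\mathcal A$, define an operator on this space by
$$R_af(y)=\int_0^\infty e^{-x}f(y+xa)\,\mathrm dx.$$
The operators $R_a$ and $\partial_v$ all commute, and $R_a$ maps $\mathcal F_n$ into itself. Integration by parts gives $R_a\partial_a=R_a-1$. Hence, for every integer $t\ge1$,
$$R_a=(1-\partial_a)^{-1}=\sum_{i=0}^{t-1}\partial_a^i+\partial_a^tR_a.\tag{B.2}$$

Set
$$t=\lceil10\log n\rceil,\qquad q=\frac{\alpha}{30t},\qquad\tau=\frac{q}{16t},\qquad\lambda=n^{-4},\qquad r_0=\lceil4\tau^{-1}\log n\rceil.$$
Since $n$ is large, $64\pi^2\le t\le n$ and $\tau^{-1}\le n^4$.

In Section B.2, we fix $f\in\mathcal F_n$ and one additional point $a_0\in\mathcal A$, which does not contribute to $Y$. Our aim is to approximate
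$$g(a)=\mathbb E\,R_af(Y)$$
by a polynomial at the points $a_0,a_1,\dots,a_K$.

### B.2 Polynomial Approximation

We first reweight the points so that their leverage scores are at most $\tau$, following an idea of Cohen et al. (2015).

**Lemma B.1.** *There are weights $w_0,\dots,w_K\in(0,1]$ such that, with*
$$\Sigma=\lambda I+\sum_{k=0}^Kw_ka_ka_k^\top,\qquad h(a)=a^\top\Sigma^{-1}a,$$
*we have $w_kh(a_k)=\min\{h(a_k),\tau\}$ for every $k$.*

*Proof.* Minimize $\log\det\Sigma-\tau\sum_k\log w_k$ over $(0,1]^{K+1}$. A minimizer exists because $\log\det\Sigma\ge d\log\lambda$, so the objective diverges when any weight tends to zero. The partial derivative in $w_k$ is $h(a_k)-\tau/w_k$. At a minimizer it is zero if $w_k<1$ and nonpositive if $w_k=1$. ∎

Put $u_k=\sqrt{w_k}\,\Sigma^{-1/2}a_k$. Then
$$\|u_k\|^2=\min\{h(a_k),\tau\},\qquad\lambda\Sigma^{-1}+\sum_{k=0}^Ku_ku_k^\top=I.\tag{B.3}$$

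The next lemma treats points of low leverage. It splits a smooth part off each source and integrates by parts, as in Bally and Caramellino (2016).

**Lemma B.2.** *There is a polynomial $T$ with $\deg T<t$ and $\|T\|_1\le n^{4t}$ such that $|g(a)-T(a)|\le n^{-6}$ for all $a\in\mathcal A$ with $h(a)\le4\tau$.*

*Proof.* **Splitting the sources.** Let $b(x)=2\sin^2(\pi x)$ on $[1,2]$. This density vanishes at both endpoints, and $\int(b')^2/b=4\pi^2$. On $[1,2]$, the $\mathrm{Gamma}(\alpha,1)$ density is at least $\alpha/(2e^2)$, and hence at least $(\alpha/30)\,b$.

Each $\gamma_k$ is a $\mathrm{Gamma}(\alpha,1)$ variable plus an independent nonnegative variable. We may therefore write
$$\gamma_k=\mathbf 1(J_k\ne0)\,U_k+\gamma_k',\qquad k=1,\dots,K.$$
Here the $U_k$ are i.i.d. with density $b$. The pairs $(J_k,\gamma'_k)$ are independent of each other and of all the $U_k$, with $\gamma_k'\ge0$. The label $J_k\in\{0,\dots,t\}$ takes each nonzero value with probability $q$.

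**A good event.** For $j=1,\dots,t$, put
$$\Sigma_j=q\lambda I+\sum_{k\ge1:\,J_k=j}w_ka_ka_k^\top.$$
By (B.3), the matrix $\Sigma^{-1/2}\Sigma_j\Sigma^{-1/2}$ has mean $q(I-u_0u_0^\top)\succeq(q/2)I$. After splitting its deterministic term into $16t$ equal parts, it is a sum of independent positive semidefinite matrices of norm at most $\tau$.

Let $\mathcal G$ be the event that $\Sigma_j\succeq(q/4)\Sigma$ for all $j$. It depends only on the labels. By Lemma E.1,
$$\mathbb P(\mathcal G^c)\le td\,e^{-q/(16\tau)}=td\,e^{-t}\le n^{-8}.$$

**The polynomial.** Define $T(a)=\sum_{i<t}\mathbb E[\mathbf 1_{\mathcal G}\,\partial_a^if(Y)]$. Then $\|T\|_1\le\sum_{i<t}d^i(tn)^i\le n^{4t}$. By (B.2),
$$|g(a)-T(a)|\le\mathbb P(\mathcal G^c)+\big|\mathbb E[\mathbf 1_{\mathcal G}\,\partial_a^tR_af(Y)]\big|.\tag{B.4}$$

**The remainder.** Suppose $h(a)\le4\tau$, and condition on labels for which $\mathcal G$ holds. For each $j$, let $x_j=\Sigma_j^{-1}a$. Then $a=v_j+v_j'$, where
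$$v_j=\sum_{k:J_k=j}c_ka_k,\qquad c_k=w_ka_k^\top x_j,\qquad v_j'=q\lambda x_j.$$
These quantities satisfy
$$\sum_{k:J_k=j}\frac{c_k^2}{w_k}+\frac{\|v_j'\|^2}{q\lambda}=a^\top\Sigma_j^{-1}a\le\frac{4h(a)}q\le\frac1t.$$
In particular, $\sum_{k:J_k=j}c_k^2\le1/t$ and $\|v_j'\|\le n^{-2}/4$.

Let $\xi_j=-\sum_{k:J_k=j}c_k\,(b'/b)(U_k)$. Its summands are independent and centered, so $\mathbb E|\xi_j|\le2\pi/\sqrt t\le1/4$. Integration by parts in the variables $U_k$ with $J_k=j$ replaces $\partial_{v_j}$ by multiplication by $\xi_j$ inside the expectation. Different values of $j$ involve disjoint sets of variables. Hence, for every $\mathcal J\subseteq\{1,\dots,t\}$,
$$\Big|\mathbb E\Big[\prod_{j\in\mathcal J}\partial_{v_j}\prod_{j\notin\mathcal J}\partial_{v'_j}\,R_af(Y)\Big]\Big|
=\Big|\mathbb E\Big[\Big(\prod_{j\in\mathcal J}\xi_j\Big)\Big(\prod_{j\notin\mathcal J}\partial_{v'_j}R_af\Big)(Y)\Big]\Big|
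\le4^{-|\mathcal J|}\Big(\frac{tn}{4n^2}\Big)^{t-|\mathcal J|}\le4^{-t}.$$
Expanding $\partial_a^t=\prod_j(\partial_{v_j}+\partial_{v'_j})$ gives $2^t$ such terms. So the right side of (B.4) is at most $n^{-8}+2^{-t}\le n^{-6}$. ∎

We next treat the points of high leverage, indexed by
$$S=\{k\in\{0,\dots,K\}:h(a_k)\ge\tau\}.$$
The following lemma iterates an elementary form of restricted invertibility (Bourgain and Tzafriri, 1987).

**Lemma B.3.** *The set $S$ can be partitioned into blocks $B_1,\dots,B_r$, with $r\le r_0$, that have the following property. For each $k\in S$ there is a linear form $\psi_k$ with $\|\psi_k\|_1\le n^5$ and $\psi_k(a_l)=\mathbf 1(k=l)$ for all $l$ in the block of $k$.*

*Proof.* We remove one block at a time. Suppose $m\ge1$ indices remain, and let $m'=\lfloor\tau m/2\rfloor+1$. If $\mathcal V$ is a subspace of dimension at most $m'-1$, then (B.3) gives
$$\sum_{k\text{ remaining}}\operatorname{dist}(u_k,\mathcal V)^2\ge\tau m-(m'-1)\ge\tau m/2.$$
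So some remaining $u_k$ is at distance at least $\sqrt{\tau/2}$ from $\mathcal V$. In particular, there are $m'$ linearly independent vectors among those remaining.

Choose as the next block $m'$ remaining vectors that span the largest volume. Each is at distance at least $\sqrt{\tau/2}$ from the span of the others, since otherwise an exchange would increase the volume. The block therefore has dual vectors $y_k$ with $y_k^\top u_l=\mathbf 1(k=l)$ and $\|y_k\|\le\sqrt{2/\tau}$. Take $\psi_k(a)=\sqrt{w_k}\,y_k^\top\Sigma^{-1/2}a$. Then $\|\psi_k\|_1\le\sqrt{2d/(\tau\lambda)}\le n^5$.

Each step removes at least a fraction $\tau/2$ of the remaining indices. Since $(K+1)e^{-\tau r_0/2}<1$, at most $r_0$ steps are needed. ∎

Partitions into independent sets are a known way to bound interpolation degrees (see Nagel and Trok, 2020). We need an explicit interpolant whose coefficients stay controlled even when points in different blocks nearly coincide.

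**Lemma B.4.** *There are $D=O(\alpha^{-1}\log^4n)$ and $M=n^{O(D)}$, depending only on $n$ and $\alpha$, and a polynomial $G$ with $\deg G\le D$ and $\|G\|_1\le M$, such that*
$$|G(a_k)-g(a_k)|\le n^{-5},\qquad k=0,1,\dots,K.$$

*Proof.* **An interpolation identity.** Let $\ell(a)$ be a polynomial in $a$ with coefficients in a commutative algebra. Suppose $\ell(a_k)$ is invertible for every $k\in S$. Define
$$V_j(a)=\sum_{k\in B_j}\psi_k(a)\,\ell(a_k)^{-1},\qquad I_\ell(a)=\sum_{j=1}^rV_j(a)\prod_{i<j}\{1-\ell(a)V_i(a)\}.$$
Telescoping gives $1-\ell I_\ell=\prod_{j=1}^r(1-\ell V_j)$. If $k\in B_j$, the $j$th factor vanishes at $a_k$. Therefore
$$I_\ell(a_k)=\ell(a_k)^{-1}\qquad\text{for all }k\in S.\tag{B.5}$$
We use this identity twice.

**Interpolating $g$.** Take $\ell(a)=1-\partial_a$ and set $H(a)=\mathbb E[(I_\ell(a)f)(Y)]$. By (B.2) and (B.5), $H(a_k)=g(a_k)$ for $k\in S$. Also $\deg H\le2r$.

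To bound the coefficients, expand $I_\ell(a)$. Each term is a scalar, times a monomial in $a$, times a product of operators $R_{a_k}$ and fewer than $r$ coordinate derivatives. By Lemma B.3, the absolute values of the scalars sum to at most $n^{O(r_0)}$. Each operator product, applied to $f$, is bounded by $(r_0n)^{r_0}$. Hence $\|H\|_1\le n^{O(r_0)}$.

**A selector.** The $K+1$ numbers $h(a_k)$ divide $[2\tau,4\tau]$ into at most $K+2$ intervals. Let $\theta$ be the midpoint of a longest one, and put $z(a)=h(a)/\theta$. This is a nonnegative quadratic polynomial with $\|z\|_1\le d^2/(\lambda\tau)\le n^{10}$. For every $k$ and every complex $\zeta$ with $|\zeta|=1$,
$$|z(a_k)-\zeta|\ge|z(a_k)-1|\ge\frac1{4(K+2)}.$$
So the scalar polynomial $I_{z-\zeta}$ has degree at most $3r$ and satisfies $\|I_{z-\zeta}\|_1\le n^{O(r_0)}$, uniformly in $\zeta$.

Let $M_0=n^{O(r_0)}$ be a common bound on $\|T\|_1$, $\|H\|_1$ and $\|I_{z-\zeta}\|_1$. Set $p=\lceil\log_2(2M_0^2n^6)\rceil$, and define
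$$\chi(a)=z(a)^p\,\operatorname{Re}\,\frac1{2\pi\mathrm i}\oint_{|\zeta|=1}\zeta^{-p}\,I_{z-\zeta}(a)\,\mathrm d\zeta.$$
Expanding a geometric series shows that
$$\frac1{2\pi\mathrm i}\oint_{|\zeta|=1}\frac{\zeta^{-p}}{x-\zeta}\,\mathrm d\zeta=\begin{cases}x^{-p},&x>1,\\0,&0\le x<1.\end{cases}$$
By (B.5), it follows that $\chi(a_k)=\mathbf 1\{z(a_k)>1\}$ for $k\in S$. For $k\notin S$ we have $z(a_k)<1/2$, so $|\chi(a_k)|\le2^{-p}M_0$.

**Combining the approximations.** Let $G=T+\chi\,(H-T)$. There are three cases.

- If $k\in S$ and $z(a_k)>1$, then $G(a_k)=H(a_k)=g(a_k)$.
- If $k\in S$ and $z(a_k)<1$, then $G(a_k)=T(a_k)$ and $h(a_k)\le4\tau$. Lemma B.2 bounds the error by $n^{-6}$.
- If $k\notin S$, then $|G(a_k)-T(a_k)|\le2^{1-p}M_0^2\le n^{-6}$ and $h(a_k)<\tau$. Lemma B.2 bounds the total error by $2n^{-6}$.

Finally, $\deg G\le D:=2p+5r_0$, and $D=O(r_0\log n)=O(\alpha^{-1}\log^4n)$. The coefficients satisfy $\|G\|_1\le M_0+2n^{10p}M_0^2=n^{O(D)}$. ∎

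### B.3 Proof of Theorem A.1

Choose $C$ large enough that $L\ge2D$, and suppose $\Delta_L(\mu,\nu)\le n^{-CL}$. We show that (1) for every $f\in\mathcal F_n$,
$$\Big|\int\mathbb E\,R_af(Y)\,(\mu-\nu)(\mathrm da)\Big|\le n^{-3},\tag{B.6}$$
and (2) that (B.6) implies $\rho_n(\mu,\nu)\le1/n$.

**Proof of part (1).** The polynomial in Lemma B.4 depends on the additional point $a_0$. We remove this dependence with a regularized Christoffel function (see Lasserre and Pauwels, 2019).

Let $\eta=n^{-5}$, $\omega=\eta/M$ and $\Phi=\Phi_D$. Let $A$ be the matrix with columns $\Phi(a_1),\dots,\Phi(a_K)$, and put $\Gamma=AA^\top+\omega^2I$. Define
$$\kappa(a)=\Phi(a)^\top\Gamma^{-1}\Phi(a),\qquad c(a)=A^\top\Gamma^{-1}\Phi(a),\qquad e(a)=\omega^2\Gamma^{-1}\Phi(a).$$
Direct calculation gives
$$\Phi(a)=Ac(a)+e(a),\qquad\|c(a)\|^2+\omega^{-2}\|e(a)\|^2=\kappa(a).\tag{B.7}$$
Consider the polynomial $Q(a)=\sum_{k=1}^Kc_k(a)\,g(a_k)$, which has degree at most $D$.

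Fix $a\in\mathcal A$ and apply Lemma B.4 with $a_0=a$. By (B.7), the resulting polynomial satisfies
$$\Big|G(a)-\sum_{k=1}^Kc_k(a)G(a_k)\Big|\le M\|e(a)\|\le\eta\sqrt{\kappa(a)}.$$
Replacing $G$ by $g$ at the $K+1$ points yields
$$|g(a)-Q(a)|\le\eta+\eta\sqrt{\kappa(a)}+\eta\sqrt{K\kappa(a)}\le2\sqrt K\,\eta\,\{1+\kappa(a)\}.\tag{B.8}$$
This holds for every $a\in\mathcal A$, with the same polynomials $Q$ and $\kappa$.

The vector $\Phi$ has at most $n^{2D}$ entries. Also $\|\Gamma^{-1}\|\le\omega^{-2}$, $\|\Gamma^{-1}A\|\le\omega^{-1}$ and $|g|\le1$. So $\|Q\|_1$ and $\|1+\kappa\|_1$ are at most $n^{O(D)}$. For $C$ large enough, (B.1) shows that the integrals of $Q$ and of $1+\kappa$ against $\mu-\nu$ are each at most $\eta$ in absolute value.

Since $\Gamma\succeq\Phi(a_k)\Phi(a_k)^\top$, we have $\kappa(a_k)\le1$ for $k\ge1$. Thus $\int(1+\kappa)\,\mathrm d(\mu+\nu)\le4\bar\alpha+1$. Both measures are positive, so (B.8) gives
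$$\Big|\int g\,\mathrm d(\mu-\nu)\Big|\le\eta+2\sqrt K\,\eta\,(4\bar\alpha+1)\le n^{-3}.$$

**Proof of part (2).** Let $(s_i,b_i)$ be a Poisson process on $(0,\infty)\times\mathcal A$ with intensity $\mathrm ds\otimes\nu$. Attach independent standard exponential marks $E_i$, and set
$$Z_u=\sum_{i:\,s_i\le u}e^{-s_i}E_i\,b_i.$$
Consider an atom of $\nu$ with weight $w$. Its coefficient in $Z_\infty$ has Laplace transform
$$\exp\Big\{-w\int_0^\infty\frac{xe^{-s}}{1+xe^{-s}}\,\mathrm ds\Big\}=(1+x)^{-w}.$$
The coefficients of different atoms are independent, so $Z_\infty$ has the law of $Y_\nu$.

For $f\in\mathcal F_n$, let $f_u(y)=\mathbb Ef(e^{-u}y+Z_u)$. Then $f_u\in\mathcal F_n$ and $f_0=f$. At time $u$, the process $Z$ jumps by $e^{-u}Ea$ at rate $\nu(\mathrm da)$. Therefore
$$\frac{\partial}{\partial u}f_u(y)=-y^\top\nabla f_u(y)+\int\{R_af_u(y)-f_u(y)\}\,\nu(\mathrm da).$$
The right side is bounded by $n\|y\|+2\nu(\mathcal A)$, so we may differentiate under the expectation over $Y$.

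Size-biasing a gamma variable adds an independent standard exponential variable to it. Hence $\mathbb E[\gamma_k\varphi(Y)]=\alpha_k\mathbb E R_{a_k}\varphi(Y)$ for bounded $\varphi$. Using $R_a\partial_a=R_a-1$,
$$\mathbb E[Y^\top\nabla f_u(Y)]=\sum_{k=1}^K\alpha_k\,\mathbb E\,R_{a_k}\partial_{a_k}f_u(Y)=\int\mathbb E\{R_af_u(Y)-f_u(Y)\}\,\mu(\mathrm da).$$
Combining the last two displays with (B.6), applied to $f_u$, gives
$$\Big|\frac{\mathrm d}{\mathrm du}\mathbb Ef_u(Y)\Big|\le n^{-3}+|\nu(\mathcal A)-\bar\alpha|\le2n^{-3}.$$
Since $f$ is $n$-Lipschitz, we also have
$$|\mathbb Ef_u(Y)-\mathbb Ef(Z_\infty)|\le n\,\big(e^{-u}\,\mathbb E\|Y\|+\mathbb E\|Z_\infty-Z_u\|\big)\le3n^2e^{-u}.$$
Integrating the derivative over $[0,n]$ now yields
$$|\mathbb Ef(Y_\mu)-\mathbb Ef(Y_\nu)|\le2n^{-2}+3n^2e^{-n}\le1/n.\qquad∎$$

## C Proof of the Moment-matching Guarantee

### C.1 A Covering Lemma

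The following is a logarithmic-degree version of the covering theorem of Diakonikolas and Kane (2020).

**Lemma C.1.** *Let $s\ge1$ and $0<\epsilon\le1/(13s)$. Let $\mathcal U$ be a subspace of dimension less than $2^s$ in the space indexed by $\{|\beta|\le s\}$. In time $(d/\epsilon)^{O(s^2)}$, one can compute a list of points with the following property. Every $x$ with $\|x\|\le1$ and $\operatorname{dist}(\Phi_s(x),\mathcal U)\le\epsilon^{2s+1}$ is within $2\epsilon$ of a listed point in the supremum norm.*

*Proof.* Put $\epsilon_j=\epsilon^{2j+1}$. We prove the claim with $j$ in place of $s$, by induction on $j=0,\dots,s$. If $j=0$, then $\mathcal U=\{0\}$ and $\Phi_0=1$, so the empty list works.

**Construction.** Let $j\ge1$, and let $\mathbf e_i$ denote the $i$th unit multi-index. Define contractions $\mathsf T$ and $\mathsf S_i$ by
$$(\mathsf Tu)_\beta=u_\beta,\qquad(\mathsf S_iu)_\beta=u_{\beta+\mathbf e_i},\qquad|\beta|\le j-1.$$
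Then $\mathsf T\Phi_j(x)=\Phi_{j-1}(x)$ and $\mathsf S_i\Phi_j(x)=x_i\Phi_{j-1}(x)$.

Take an $\epsilon_j$-net of $[-1,1]$ with at most $2/\epsilon_j$ points. For each coordinate $i$ and net point $y$, consider the positive definite quadratic form
$$\mathcal Q_{i,y}(u)=\|\mathsf S_iu-y\mathsf Tu\|^2+\epsilon_j^2\|u\|^2$$
on $\mathcal U$. Diagonalize it simultaneously with $\|\mathsf Tu\|^2$. This gives a $\mathcal Q_{i,y}$-orthogonal decomposition $\mathcal U=\mathcal U^+_{i,y}\oplus\mathcal U^-_{i,y}$ such that
$$\|\mathsf Tu\|>\tfrac2\epsilon\,\mathcal Q_{i,y}(u)^{1/2}\ \text{ on }\mathcal U^+_{i,y}\setminus\{0\},\qquad\|\mathsf Tu\|\le\tfrac2\epsilon\,\mathcal Q_{i,y}(u)^{1/2}\ \text{ on }\mathcal U^-_{i,y}.$$

Call $(i,y)$ *large* if $\dim\mathcal U^+_{i,y}>\frac12\dim\mathcal U$. If $(i,y)$ and $(i,y')$ are both large, then $\mathcal U^+_{i,y}$ and $\mathcal U^+_{i,y'}$ share a nonzero vector $u$. For this vector,
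$$|y-y'|\,\|\mathsf Tu\|\le\mathcal Q_{i,y}(u)^{1/2}+\mathcal Q_{i,y'}(u)^{1/2}<\epsilon\|\mathsf Tu\|,$$
so $|y-y'|<\epsilon$.

Build the list as follows. If every coordinate has a large pair, choose one pair $(i,y_i^*)$ for each coordinate and include the point $y^*$. For every pair that is not large, include the list at level $j-1$ for the subspace $\mathsf T\mathcal U^+_{i,y}$, whose dimension is less than $2^{j-1}$.

**Correctness.** Suppose $\|x\|\le1$ and $u\in\mathcal U$ satisfies $\|u-\Phi_j(x)\|\le\epsilon_j$. Let $y_i$ be the net point nearest to $x_i$. If every $(i,y_i)$ is large, then $\|x-y^*\|_\infty\le2\epsilon$.

Otherwise, fix a pair $(i,y_i)$ that is not large. Since $\|\Phi_j(x)\|\le\sqrt{j+1}$,
$$\mathcal Q_{i,y_i}(u)^{1/2}\le2\epsilon_j+\epsilon_j\sqrt j+\epsilon_j\big(\sqrt{j+1}+1\big)\le6j\epsilon_j.$$
Write $u=u^++u^-$ in the corresponding decomposition. Orthogonality gives $\|\mathsf Tu^-\|\le12j\epsilon_j/\epsilon$. Hence
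$$\|\Phi_{j-1}(x)-\mathsf Tu^+\|\le13j\epsilon_j/\epsilon\le\epsilon_{j-1},$$
and the induction hypothesis applies.

The recursion has depth $s$ and branching factor at most $2d/\epsilon_s$, which gives the running time. ∎

### C.2 Proof of Theorem A.2

Write $\Phi=\Phi_L$. It has at most $n^{2L}\le\delta^{-2}$ entries, each of which is $L$-Lipschitz on $\mathcal A$. So $\Phi$ is $\delta^{-2}$-Lipschitz on $\mathcal A$.

**Subspace.** The matrix $\mathsf M=\int\Phi\Phi^\top\mathrm d\mu$ has rank at most $K$. Its estimate $\widehat{\mathsf M}=(\widehat m_{\beta+\beta'})$ satisfies $\|\widehat{\mathsf M}-\mathsf M\|\le\delta^{64s-2}$. Let $\mathcal U$ be the span of the top $K$ eigenvectors of $\widehat{\mathsf M}$, or the whole space if its dimension is smaller than $K$.

By Weyl's inequality, $x^\top\mathsf Mx\le2\delta^{64s-2}$ for every unit vector $x\perp\mathcal U$. Since $\alpha_k\ge1/n$,
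$$\operatorname{dist}(\Phi(a_k),\mathcal U)^2\le2n\,\delta^{64s-2}\le\delta^{20(2s+1)}.$$

**Cover.** Restrict the vectors of $\mathcal U$ to the coordinates $|\beta|\le s$. The resulting subspace has dimension at most $K<2^s$. Apply Lemma C.1 to it with $\epsilon=\delta^{10}$, and project the listed points onto $\mathcal A$.

Each $a_k$ is then within $2\sqrt d\,\delta^{10}$ of a listed point $\widetilde a_k$, so $\|\Phi(\widetilde a_k)-\Phi(a_k)\|\le\delta^7$. Keep only the listed points $v$ with $\operatorname{dist}(\Phi(v),\mathcal U)\le2\delta^7$. Every $\widetilde a_k$ is kept.

**Match.** Find a positive measure $\nu_1$ on the kept points such that $|m_\beta(\nu_1)-\widehat m_\beta|\le2\delta^6$ for all $|\beta|\le L$. The measure $\sum_k\alpha_k\delta_{\widetilde a_k}$ meets these constraints with slack at least $\delta^6/2$, and every feasible measure has mass at most $n+1$. The linear program can therefore be solved after rounding its data to $O(\log(1/\delta))$ bits. Its solution satisfies $\Delta_L(\mu,\nu_1)\le3\delta^6$.

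**Prune.** Let $\Pi$ be the orthogonal projection onto $\mathcal U$. If the current measure has more than $K$ atoms, there is a nontrivial relation $\sum_vc_v\Pi\Phi(v)=0$ on its support. Choose its sign so that $\sum_vc_v\ge0$, which makes some $c_v$ positive. Subtract from the weights the largest multiple of $c$ that leaves them nonnegative. This removes an atom, preserves the integral of $\Pi\Phi$, and does not increase the mass.

Repeating this step gives a measure $\nu$ with at most $K$ atoms, and
$$\Delta_L(\nu,\nu_1)\le\Big\|\int(I-\Pi)\Phi\,\mathrm d(\nu-\nu_1)\Big\|\le4(n+1)\delta^7\le8\delta^6.$$
Thus $\Delta_L(\mu,\nu)\le11\delta^6\le\delta$. Every step takes time $\delta^{-O(s^2)}$. ∎

## D Proofs for the Applications

### D.1 Proof of Proposition A.1

Words are exchangeable, so it suffices to compare the count vectors of documents. Let $\mathcal E$ be a set of count vectors with sum $N$. Put $x_0=\max\{\bar\alpha,1\}$ and $\Lambda=N/x_0$. Let $f(y)$ be the probability that independent Poisson variables with means $\Lambda y_1,\dots,\Lambda y_d$ form a vector in $\mathcal E$.

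Differentiating a Poisson expectation with respect to its mean takes a forward difference of the integrand. So $j$th derivatives of $f$ in unit directions are bounded by $(2\Lambda\sqrt d)^j$, and $f\in\mathcal F_{n^2}$.

Conditional on their sum, the Poisson variables are multinomial. The representation in Example 1 therefore gives
$$\mathbb Ef(Y_\mu)=p_N\,P^{(N)}_\mu(\mathcal E),\qquad p_N=\mathbb E\big[e^{-\Lambda\bar\gamma}(\Lambda\bar\gamma)^N/N!\big].$$
The same identity holds for $\nu$ with the same $p_N$, because $\nu$ also has mass $\bar\alpha$.

It remains to bound $p_N$ from below. On $[x_0,x_0+1/N]$ we have $\Lambda\bar\gamma\in[N,N+1]$, so the integrand is at least $e^{-2}N^{-1/2}$. On this interval the density of $\bar\gamma$ is at least $\bar\alpha/15$ if $\bar\alpha\le1$. If $\bar\alpha>1$, Stirling's formula shows that it is at least a constant times $\bar\alpha^{-1/2}$. In both cases $p_N$ is at least a constant times $n^{-5/2}$, and hence at least $n^{-3}$. ∎

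### D.2 Proof of Theorem 1

Take $L$ from Theorem A.1 with $n^4$ in place of $n$, and put $\delta=\frac12n^{-4CL}$. Then $L=O(\alpha^{-1}\log^4n)$ and $\log(1/\delta)=O(\alpha^{-1}\log^5n)$.

Use documents of length $2L$ to estimate all the probabilities in (2) with $j\le2L$. Convert them to moment estimates using (1), and set $\widehat m_0=\bar\alpha$. By Hoeffding's inequality, a union bound and Lemma E.2, a sample of $\delta^{-O(s)}$ documents gives accuracy $\delta^{64s}$ with probability at least $0.99$.

Apply Theorem A.2, and rescale its output to have mass $\bar\alpha$. Rescaling changes each moment by at most $\delta$, so $\Delta_L(\mu,\nu)\le2\delta$. Theorem A.1 gives $\rho_{n^4}(\mu,\nu)\le n^{-4}$. Since $\mathcal F_{n^2}\subseteq\mathcal F_{n^4}$, Proposition A.1 yields
$$d_{\mathrm{TV}}\big(P^{(N)}_\mu,P^{(N)}_\nu\big)\le1/n\le\varepsilon.$$
The sample and time bounds follow from $s=O(\log n)$. ∎

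### D.3 Proof of Theorem 2

**Proof of part (a).** Take $L$ as in Section D.2. Equations (1) and (2) give $\Delta_L(\mu,\nu)=0$. Now apply Theorem A.1 and Proposition A.1 as above.

**Proof of part (b).** The simplex on three words contains a circle of radius $1/3$. Inscribe a regular $2K$-gon in this circle. Let $\mu$ put mass $\alpha$ on each even vertex, and let $\nu$ put mass $\alpha$ on each odd vertex.

A polynomial of degree less than $K$ restricts to a trigonometric polynomial of degree less than $K$ on the circle. Its average over either set of vertices equals its average over the circle. So $\Delta_{K-1}(\mu,\nu)=0$, and hence $P^{(K-1)}_\mu=P^{(K-1)}_\nu$.

Now let $x=1/(8K)$ and $\alpha'=(K-1)\alpha$. Since $1-\vartheta_1\sim\mathrm{Beta}(\alpha',\alpha)$ and $\alpha\le1$,
$$\mathbb P(\vartheta_1\ge1-x)\ge\frac{x^{\alpha'}}{\alpha'\,\mathrm B(\alpha',\alpha)}=\frac{x^{\alpha'}}K\cdot\frac{\Gamma(1+\alpha+\alpha')}{\Gamma(1+\alpha)\Gamma(1+\alpha')}\ge\frac{x^{\alpha'}}K.$$
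The last step uses log-convexity of the gamma function. The $K$ events $\{\vartheta_k\ge1-x\}$ are disjoint, so one of them occurs with probability at least $x^{K\alpha}\ge7/8$. When it does, the document's word distribution is within $1/(12K)$ of a topic of its own model.

If $N\ge288K^2$, Chebyshev's inequality shows that the empirical word frequencies are within $1/(6K)$ of the word distribution with probability at least $7/8$. Distinct vertices are at least $2/(3K)$ apart. So the parity of the vertex nearest to the empirical frequencies identifies the model with probability at least $3/4$ under each model. The total variation distance is therefore at least $1/2$. ∎

### D.4 Proof of Proposition A.2

The $\mathrm{Gamma}(\alpha,1)$ density is decreasing. Its total variation distance from its shift by $c$ is therefore its mass on $[0,|c|]$, which is at most $2|c|^\alpha$. Each $\gamma_k$ has such a variable as an independent summand, so it obeys the same bound.

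For $v\in\mathbb R^d$, let $x=\operatorname{Cov}(X)^{-1}v$. Then $\|x\|\le4n\|v\|$ and
$$v=\sum_k(\alpha_ka_k^\top x)\,a_k+\Omega x.$$
A shift of $X$ by $v$ can thus be produced by shifting each $\gamma_k$ by at most $4n^2\|v\|$ and shifting $W$ by $\Omega x$. The last shift costs at most $(x^\top\Omega x)^{1/2}\le\|x\|$ in total variation, since $\Omega\preceq I$. Hence
$$d_{\mathrm{TV}}(X,X+v)\le2K(4n^2\|v\|)^\alpha+4n\|v\|.$$
Averaging over $v=\sigma Z$ and using Jensen's inequality,
$$d_{\mathrm{TV}}(X,X+\sigma Z)\le8n^{-5/2}+4n^{-9/2}\le n^{-2}.$$

For a Borel set $\mathcal E$, let $f(y)=\mathbb P(y+W+\sigma Z\in\mathcal E)$. Split $\sigma Z$ into $j$ independent Gaussian vectors with covariance $\sigma^2I/j$, and place one derivative on each of their densities. This bounds the $j$th derivatives of $f$ in unit directions by $(\sqrt j/\sigma)^j$. So $f\in\mathcal F_{1/\sigma}$, and
$$d_{\mathrm{TV}}(X+\sigma Z,\;Y_\nu+W+\sigma Z)\le\rho_{1/\sigma}(\mu,\nu).$$
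The triangle inequality completes the proof. ∎

### D.5 Proof of Theorem 3

**Normalization.** The vector $X$ lies in the range of $\mathsf C=\operatorname{Cov}(X)=\sum_k\alpha_ka_ka_k^\top+\Omega$. We may assume $\mathsf C\ne0$. For every $v$, the fourth cumulant of $v^\top X$ is
$$6\sum_k\alpha_k(v^\top a_k)^4\le\frac6\alpha\,(v^\top\mathsf Cv)^2.$$
Apply Chebyshev's inequality in coordinates where $\mathsf C$ is the identity on its range. It shows that the sample covariance $\widehat{\mathsf C}$ of $n^{O(1)}$ observations satisfies $\mathsf C/2\preceq\widehat{\mathsf C}\preceq2\mathsf C$ with probability at least $0.995$.

Restrict to the range of $\widehat{\mathsf C}$ and apply the map $(\alpha/2)^{1/2}\widehat{\mathsf C}^{-1/2}$. In the new coordinates, $(\alpha/4)I\preceq\operatorname{Cov}(X)\preceq\alpha I$. In particular $\alpha_k\|a_k\|^2\le\alpha$, so every $a_k$ lies in the unit ball.

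**Fitting.** Let $\sigma=n^{-6/\alpha}$. Take $L$ from Theorem A.1 with $1/\sigma$ in place of $n$, and put $\delta=\sigma^{CL}$. Then $\log(1/\delta)=O(\alpha^{-6}\log^5n)$.

The cumulants of $X$ equal those of $Y_\mu$, except for the known noise covariance at order two. Also $\mathbb E\|X\|^j\le\{O(n+j)\}^j$ for every $j$. By Chebyshev's inequality, a union bound and Lemma E.2, a fresh sample of size $\delta^{-O(s)}$ estimates the moments of $\mu$ up to order $2L$ within $\delta^{64s}$, with probability at least $0.995$.

Theorems A.2 and A.1, both with $1/\sigma$ in place of $n$, now give a measure $\nu$ with at most $K$ atoms and $\rho_{1/\sigma}(\mu,\nu)\le\sigma$. Return $Y_\nu+W+\sigma Z$, mapped back to the original coordinates. By Proposition A.2, its distance from $X$ is at most $n^{-2}+\sigma\le\varepsilon$. The running time is $\delta^{-O(s^2)}=\exp\{O(\alpha^{-6}\log^7n)\}$. ∎

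## E Technical Lemmas

The first lemma is the lower matrix Chernoff bound of Tropp (2012, Theorem 1.1), with deviation parameter $1/2$.

**Lemma E.1.** *Let $X_1,\dots,X_m$ be independent random positive semidefinite $d\times d$ matrices with $\|X_i\|\le\tau$. Let $\Lambda$ be the smallest eigenvalue of $\sum_i\mathbb EX_i$. Then*
$$\mathbb P\Big\{\lambda_{\min}\Big(\sum_iX_i\Big)\le\Lambda/2\Big\}\le d\,e^{-\Lambda/(8\tau)}.$$

The second lemma controls the passage from moments to cumulants.

**Lemma E.2.** *Suppose $B\ge1$ and $\mathbb E\|X\|^j\le B^j$ for $j\le J$. If all moments of $X$ of order at most $J$ are known within $\epsilon\le1$, then its cumulants of order at most $J$ can be computed within $(2BJ)^{O(J)}\epsilon$, in time $(2dJ)^{O(J)}$.*

*Proof.* For $j\le J$, the cumulant of $X_{i_1},\dots,X_{i_j}$ equals
$$\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{F\in\mathcal P}\mathbb E\prod_{l\in F}X_{i_l},$$
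where $\mathcal P$ ranges over the partitions of $\{1,\dots,j\}$. There are at most $J^J$ partitions, and each coefficient is at most $J^J$ in absolute value. Replacing the moments by their estimates changes each product by at most $J(2B)^J\epsilon$. ∎

For $X=Y_\mu$ one may take $B=\bar\alpha+J$, since $\|Y_\mu\|\le\sum_k\gamma_k\sim\mathrm{Gamma}(\bar\alpha,1)$. In Sections D.2 and D.5 we have $J=2L\le n^{O(1)}$, so the error is amplified by at most $n^{O(L)}\le\delta^{-O(1)}$.
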